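\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newenvironment{announce}[1]
 {\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}

\newcommand{\K}{\Bbbk}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\m}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\MN}{\mathcal N}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{Hilbert schemes of singular surfaces and nilpotent commuting varieties}
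\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
The Hilbert schemes of points of a surface with du Val singularities are
irreducible, and it has been asked whether any other normal surface has this
property. We show that many do: all double points are allowed, and so are all
hypersurface triple points whose tangent cone is not a triple plane. The proof
bounds nested punctual Hilbert schemes by means of nilpotent commuting
varieties. Conversely, in characteristic zero, a normal surface with this
property has only hypersurface singularities. The method also shows that the
Hilbert scheme of $n$ points of $\A^3$ is irreducible for $n\leqslant 23$ in
characteristic different from $3$.

\tableofcontents

\section{Introduction}

We work over an algebraically closed field $\K$. Its characteristic is
unrestricted unless we say otherwise. A surface is an integral
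quasi-projective scheme of dimension two.

For a variety $X$, write $X^{[n]}$ for the Hilbert scheme of its subschemes of
length $n$. When $X$ is an integral curve, all the $X^{[n]}$ are irreducible
exactly when the singularities of $X$ are planar \cite{AIK,Re,KK}. For
surfaces, irreducibility was proved by Fogarty in the smooth case \cite{Fo} and
by Zheng for du Val singularities \cite{Zh}; see \cite{CGGS,CY} for an approach
through quiver varieties. Reducibility for large $n$ is known for the cone over
the twisted cubic \cite{Zh}, for cones of degree at least five \cite{MP}, and
for hypersurfaces with a point of multiplicity at least five \cite{GL}.
Jelisiejew's list of problems contains the following question
\cite[Problem XII]{Je}, which is still recorded as open in the 2026 version.
\begin{quote}
If a normal surface $X$ has a singularity that is not du Val, must $X^{[n]}$ be
reducible for some $n$?
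\end{quote}

Our purpose is to answer this question. The tool comes from the work of Bulois
and Evain \cite{BE}. They identify nested punctual Hilbert schemes of the plane
with quotients of varieties of commuting nilpotent pairs in a parabolic
subalgebra, equipped with a cyclic vector, and they compute dimensions on the
matrix side. A hypersurface singularity is a free module over the ring of a
plane. Hence the same dictionary, with several generating vectors instead of
one, gives information on its ideals.

Let $S=\K[[x,y,z]]$, with maximal ideal $\m$. We call $f\in S$ \emph{mild} if
it is not congruent modulo $\m^4$ to the cube of a linear form (zero included).
Thus either $f$ has order at most two, or it has order three and its initial
form is not a cube.

\begin{announce}{Theorem \ref{thmSurfaces}}
Let $X$ be a surface whose completed local rings at closed points all have the
form $S/(f)$ with $f$ mild. Then $X^{[n]}$ is irreducible of dimension $2n$ for
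every $n$.
\end{announce}

The answer to the question is therefore negative. In characteristic zero,
$x^2+y^3+z^7=0$ and $x^3+y^3+z^3=0$ are counterexamples. The theorem covers
every integral double cover of a smooth surface, normal or not.

Some restriction on the singularities is needed, and we prove the following
necessary conditions.

\begin{announce}{Theorem \ref{thmEdim} and Proposition \ref{propWeights}}
Let $X$ be a normal surface in characteristic zero, with all $X^{[n]}$
irreducible. Then every singularity of $X$ is a hypersurface singularity of
multiplicity at most four. For coprime $a,b\geqslant1$, its equation has order
at most $2(a+b)$ for the weights $(a,b,1)$, in every system of formal
coordinates.
\end{announce}

For instance, $x^3+y^9+z^9=0$ has reducible Hilbert schemes. For the two most
common classes of singularities, these results give a complete criterion.

\begin{announce}{Corollary \ref{coroClasses}}
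Let $X$ be a normal surface in characteristic zero. If its singularities are
rational, all $X^{[n]}$ are irreducible if and only if these singularities are
du Val. If they are log canonical, all $X^{[n]}$ are irreducible if and only if
they are hypersurface singularities.
\end{announce}

We do not obtain a classification of all normal surfaces. The undecided cases
are certain hypersurface points of multiplicity three or four, see
Remark~\ref{remOpen}.

Theorem \ref{thmSurfaces} is deduced from a smoothing theorem in $\A^3$, which
has two further consequences in characteristic different from $3$.

\begin{announce}{Theorem \ref{thmAlgebras}}
A finite local algebra whose Hilbert function satisfies $H(1)\leqslant3$ and
$H(3)\leqslant 8$ is smoothable. The bound $8$ is optimal.
\end{announce}

\begin{announce}{Theorem \ref{thm23}}
The scheme $(\A^3)^{[n]}$ is irreducible for $n\leqslant 23$.
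\end{announce}

The last statement was known for $n\leqslant 11$ \cite{DJNT} and fails for
$n\geqslant78$ \cite{Ia2}. Locating the threshold is \cite[Problem V]{Je}.

Two classical arguments enter the proofs besides \cite{BE}. We add one point at
a time by projectivizing the universal ideal, as Ellingsrud and Lehn do on
smooth surfaces \cite{EL}. In dimension three this loses as many dimensions as
the socle has, and we compensate by counting chains of three ideals. We then
descend from $\A^3$ to a hypersurface by counting equations, as \cite{AIK} does
for plane curves.

\section{Surfaces with reducible Hilbert schemes}

We begin with the obstructions to irreducibility, which rest on direct
constructions of ideals.

A finite subscheme of a variety $X$ is \emph{smoothable in $X$} if it is a limit
of reduced subschemes of the smooth locus. These subschemes form an irreducible
component of $X^{[n]}$, of dimension $n\dim X$. We use three standard facts.
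\begin{itemize}
\item Near a disjoint union, the Hilbert scheme is \'etale locally the product
of the Hilbert schemes near the pieces. So a union is smoothable if and only if
each piece is, and if $X^{[n]}$ is reducible then so is $X^{[n+1]}$.
\item A finite scheme which is smoothable in some variety is smoothable in every
smooth variety containing it \cite{BJ}.
\item For a proper morphism, the dimension of the fibre is upper semicontinuous
on the target.
\end{itemize}
We write $\ell(M)$ for the length of a module and $\mu(M)$ for its minimal
number of generators. For $f\in S$, we denote by $\HH^n(f)$ the projective
variety of ideals of colength $n$ in $S$ which contain $f$. It depends only on
$f$ modulo $\m^n$.

For curves, the canonical module is the known obstruction at a non-Gorenstein
point \cite{Re,KK}. It also provides one for surfaces.

\begin{prop}\label{propGor}
If a normal surface $X$ is not Gorenstein, then some $X^{[n]}$ is reducible.
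\end{prop}
\begin{proof}
Let $A=\OO_{X,o}$ be a non-Gorenstein local ring, $m$ its multiplicity and
$\omega$ its canonical module, so that $\mu(\omega)\geqslant2$. A general map
$\omega\to A$ is an isomorphism at any prescribed finite set of primes of height
one. Hence there are divisorial ideals
$\mathfrak a_1,\dots,\mathfrak a_m$, all isomorphic to $\omega$, no two of which
have a common associated prime. By prime avoidance, choose
$g_i\in\bigcap_{j\neq i}\mathfrak a_j$ which is a nonzerodivisor modulo
$\mathfrak a_i$. Put
\[L=\textstyle\bigcap_i\mathfrak a_i,\qquad I=L+(g_1,\dots,g_m).\]
No prime of height one contains $I$, so $I$ has finite colength. A sum
$\sum u_ig_i$ lies in $L$ if and only if $u_i\in\mathfrak a_i$ for all $i$. This
gives an exact sequence
\begin{equation}\label{eqExt}
0\to\omega^{\oplus m}\to A^{m}\oplus L\to I\to0 .
\end{equation}
The module $L$ is maximal Cohen--Macaulay of rank one. Its quotient by a minimal
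reduction of the maximal ideal has length $m$, so $\mu(L)\leqslant m$.

Suppose that $I$ is smoothable in $X$, by a flat family over a smooth pointed
curve $(C,0)$ with local parameter $s$. Let $\tilde A$ be the local ring of
$X\times C$ at $(o,0)$, let $\tilde I$ be the ideal of the family, and let
$\tilde\omega=\omega\otimes_A\tilde A$ be the canonical module. Since $s$ is a
nonzerodivisor on $\tilde A/\tilde I$, local duality gives
$\Ext^2(\tilde I,\tilde\omega)=\Ext^3(\tilde A/\tilde I,\tilde\omega)=0$. Thus
the map
\[\Ext^1_{\tilde A}(\tilde I,\tilde\omega)\to
\Ext^1_{\tilde A}(\tilde I,\omega)=\Ext^1_A(I,\omega)\]
is onto, and \eqref{eqExt} is the reduction modulo $s$ of an extension $E$ of
$\tilde I$ by $\tilde\omega^{\oplus m}$. By Nakayama's lemma,
$\mu(E)\leqslant2m$. At the generic point of $\{o\}\times C$, the ideal
$\tilde I$ is the unit ideal and the extension splits. There $E$ needs
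$m\mu(\omega)+1>2m$ generators, a contradiction.
\end{proof}

\begin{thm}\label{thmEdim}
Assume $\operatorname{char}\K=0$. If a normal surface $X$ has a point of
embedding dimension at least four, or of multiplicity at least five, then
$X^{[n]}$ is reducible for all large $n$.
\end{thm}
\begin{proof}
Let $(A,\mathfrak n)$ be the local ring of the point and $m$ its multiplicity.
If $m\geqslant5$, we use Iarrobino's count \cite{Ia1}, as do \cite{MP,GL}. The
space $\mathfrak n^j/\mathfrak n^{j+1}$ has dimension $mj+O(1)$. Its subspaces
of middle dimension give a family of dimension $m^2j^2/4+O(j)$ of ideals of
colength $n=mj^2/2+O(j)$. This dimension exceeds $2n$ for large $j$.

Suppose now that $m\leqslant4$ and that the embedding dimension is at least
four. By Proposition \ref{propGor} we may take $A$ Gorenstein. Its quotient by a
minimal reduction of $\mathfrak n$ is Gorenstein of length at most four, hence
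has embedding dimension at most two. So $A$ has embedding dimension four. Being
Gorenstein of codimension two, $\hat A$ is a quotient of
$\K[[x_1,\dots,x_4]]$ by two equations of order at least two.

Call a seven-dimensional space $U$ of quadratic forms \emph{bad} if the ideal
$U+(x_1,\dots,x_4)^3$ is not smoothable in $\A^4$. It suffices to show that
every two-dimensional space $V$ of quadratic forms lies in a bad space. Badness
is an open condition, and the projection from the variety of flags $V\subset U$
is open. So the spaces $V$ lying in no bad space form a closed $\GL_4$-stable
subset of a Grassmannian. If this subset were nonempty, it would contain the
unique Borel-fixed point $\langle x_1^2,x_1x_2\rangle$. But the space
\[\langle x_1^2,\ x_1x_2,\ x_2^2,\ x_3^2,\ x_3x_4,\ x_4^2,\ x_1x_4+x_2x_3\rangle\]
is bad: it defines a point of $(\A^4)^{[8]}$ whose tangent space has dimension
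$25<32$ \cite[Proposition 5.1]{CEVV}.
\end{proof}

For hypersurfaces, the count can be improved by using weights.

\begin{lm}\label{lmWeights}
Give $x,y,z$ the weights $a,b,1$, with $a,b\geqslant1$ coprime, and let $d$ be a
positive element of $a\N+b\N$. There is a sequence $n_r\to\infty$ such that
\[\dim\HH^{n_r}(f)\geqslant\Big(\frac d{a+b}-o(1)\Big)n_r,\]
uniformly for all $f\in S$ of weighted order at least $d$.
\end{lm}
\begin{proof}
By semicontinuity, we may assume that the part $f_d$ of weight $d$ is not
divisible by $z$. Let $A=S/(f)$, filtered by the weight ideals
$A_{\geqslant i}$. The associated graded ring $\K[x,y,z]/(f_d)$ is free over
$\K[z]$. Lifting a homogeneous basis identifies its completion with $A$ as a
filtered $\K[[z]]$-module. Its Hilbert series is
$(1-t^d)/\big((1-t)(1-t^a)(1-t^b)\big)$, so its Hilbert function is
$h(i)=di/(ab)+O(1)$.

Put $w=a+b$, $j=wr$, $\theta=dr/(ab)$, and consider the ideal
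\[I^0=\sum_{i=1}^{w}z^{(w-i)r}A_{\geqslant i(r+1)} .\]
It lies between $A_{\geqslant j+w}$ and $A_{\geqslant j+1}$, and its colength is
$n_r=dw^2r^2/(2ab)+O(r)$. For $1\leqslant i\leqslant w$, the graded pieces of
weight $j+i$ of $I^0$ and of $A/I^0$ have dimensions
\[u_i=h(i(r+1))=i\theta+O(1),\qquad v_i=h(j+i)-u_i=(w-i)\theta+O(1).\]
Set $u_0=0$ and, for $0\leqslant k\leqslant w$,
\[\delta_k=\sum_{i\geqslant1,\ i+k\leqslant i'\leqslant w}(u_i-u_{i-1})v_{i'}
=\binom{w-k+1}3\theta^2+O(r).\]

Let $\mathcal G$ be the variety of $\K[[z]]$-submodules $I$ between
$A_{\geqslant j+w}$ and $A_{\geqslant j+1}$ whose graded pieces have the same
dimensions as those of $I^0$. Such an $I$ has a filtered basis with
$u_i-u_{i-1}$ elements of weight $j+i$. Its associated graded module varies in a
tower of Grassmann bundles, and the higher terms of the basis elements can be
chosen freely in a graded complement. So $\mathcal G$ is irreducible of
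dimension $\delta_0$. Likewise, the $\K[[z]]$-linear maps $I\to A/I$ which raise
the filtration by $k$ form a vector bundle of rank $\delta_k$ on $\mathcal G$.

Multiplication by $x$ and by $y$ are sections of these bundles for $k=a$ and
$k=b$. Their common zeros are ideals, and $I^0$ is one of them. Hence
\[\dim\HH^{n_r}(f)\geqslant\delta_0-\delta_a-\delta_b
=\frac{abw}2\,\theta^2+O(r)=\frac dw\,n_r+O(r).\qedhere\]
\end{proof}

\begin{prop}\label{propWeights}
Let $X$ be a surface with a completed local ring $S/(f)$. Suppose that $f$ has
order $d>2(a+b)$ for the weights $(a,b,1)$, with $a,b\geqslant1$ coprime. Then
$X^{[n]}$ is reducible for all large $n$.
\end{prop}
\begin{proof}
Choose such a pair with $a+b$ minimal. By Lemma \ref{lmWeights}, it is enough to
show that $d\in a\N+b\N$. This holds if $a=1$, if $b=1$, or if $d\geqslant ab$.
Otherwise we compare with neighbouring weights, a device used in the study of
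canonical thresholds \cite{Ch}. Write $(a,b)=(a_1,b_1)+(a_2,b_2)$ with positive
entries and $ab_1-a_1b=1$. Both pairs are coprime. The corresponding orders of
$f$ satisfy $d_1\geqslant da_1/a$ and $d_2\geqslant db_2/b$. So
$d_1+d_2\geqslant d-d/(ab)>d-1$. Then $d_1+d_2\geqslant d$, and one of the two
pairs contradicts minimality.
\end{proof}

\section{From ideals to commuting matrices}

We now set up the passage to matrices and draw two dimension bounds from it.
Throughout, $R=\K[[y,z]]$.

Let $\mathfrak q_{2,n}\subset M_n(\K)$ be the algebra of matrices preserving a
fixed flag $V_1\subset V_2\subset\K^n$ with $\dim V_i=i$. For $\mathfrak w=M_n$
or $\mathfrak q_{2,n}$, let $\MN(\mathfrak w)$ be the variety of commuting
nilpotent pairs in $\mathfrak w$. Bulois and Evain prove, in every
characteristic, that
\begin{equation}\label{eqBE}
\dim\MN(\mathfrak q_{2,n})=\dim\mathfrak q_{2,n}-1
\end{equation}
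\cite[Theorem 7.3]{BE}. Let $Q^e(M_n)$ be the variety of submodules of colength
$n$ in $R^e$. Let $Q^e(\mathfrak q_{2,n})$ be the variety of chains of
submodules of colengths $n,n-1,n-2$. The next lemma is the part of the
correspondence of \cite[Theorem 3.2]{BE} that we need, with $e$ vectors. For
$M_n$, see also \cite{Ba}.

\begin{lm}\label{lmDict}
Let $\Sigma\subset\MN(\mathfrak w)$ be constructible and stable under
conjugation by $\mathfrak w^\times$. The points of $Q^e(\mathfrak w)$ for which
$(y,z)$ acts on the quotient of length $n$ by a pair of $\Sigma$ form a set of
dimension at most $\dim\Sigma-\dim\mathfrak w+en$.
\end{lm}
\begin{proof}
Consider the tuples $(\sY,\sZ,v_1,\dots,v_e)\in\Sigma\times(\K^n)^e$ such that
the $v_i$ generate $\K^n$ as a module. Each defines a surjection $R^e\to\K^n$.
Send it to the kernel, together with the preimages of $V_1$ and $V_2$ in the
parabolic case. This morphism maps onto the set in question. Its fibres are the
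orbits of $\mathfrak w^\times$, which acts freely because the $v_i$ generate.
\end{proof}

For $f\in S$ and $n\geqslant2$, let $\FF^n(f)$ be the projective variety of
chains of ideals $I_n\subset I_{n-1}\subset I_{n-2}$ of $S$ with
$\ell(S/I_i)=i$ and $f\in I_n$.

\begin{prop}\label{propDouble}
If $f$ has order two, then $\dim\FF^n(f)\leqslant2n-1$.
\end{prop}
\begin{proof}
After a linear change of coordinates, $S/(f)\cong R^2$ as an $R$-module, by
Weierstrass division. So $\FF^n(f)$ embeds in $Q^2(\mathfrak q_{2,n})$. Apply
Lemma \ref{lmDict} and \eqref{eqBE}.
\end{proof}

Triple points require a finer invariant. The \emph{type} of a $\K[[z]]$-module
$T$ of finite length is the sequence $t=(t_1\geqslant t_2\geqslant\cdots)$ with
$t_i=\dim z^{i-1}T/z^iT$. If $P$ has type $p$, then
$\dim\Hom_{\K[[z]]}(P,T)=\sum p_it_i$. We put
\[|t|=\sum_i t_i,\qquad\gamma(t)=\sum_i\binom{t_i+1}2 .\]

\begin{lm}\label{lmType}
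The submodules $K\subset R^e$ of colength $n$ such that the kernel of $y$ on
$R^e/K$ has type $t$ form a set of dimension at most $en-\gamma(t)$. Each of
them satisfies $\mu(K)=e+t_1$.
\end{lm}
\begin{proof}
Fix a nilpotent $\sY\in M_n$. Restriction to $\Ker\sY$ maps the centralizer of
$\sY$ onto a parabolic subalgebra $\mathfrak p$ of $\mathfrak{gl}(\Ker\sY)$
\cite[Lemma 4.4]{BE}. Assume $\dim\Ker\sY=|t|$, and let $O$ be the nilpotent
orbit of type $t$ in $\mathfrak{gl}(\Ker\sY)$. It has codimension $\sum t_i^2$.

Consider the pairs made of an element of $O$ and a partial flag stable under it,
of the shape defining $\mathfrak p$. Projecting to the flag shows that they form
a variety of dimension $|t|^2-\kappa$, where $\kappa$ is the codimension of
$O\cap\mathfrak p$ in $\mathfrak p$. Every stable partial flag refines to a
stable complete flag, and the complete flags stable under an element of $O$ form
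a variety of dimension $\sum\binom{t_i}2$ \cite{Sp}. Projecting to $O$ therefore
gives
\[\kappa\geqslant\sum t_i^2-\sum\binom{t_i}2=\gamma(t).\]
There are finitely many orbits of $\sY$. So the pairs $(\sY,\sZ)\in\MN(M_n)$
for which $\sZ$ has type $t$ on $\Ker\sY$ form a set of dimension at most
$n^2-\gamma(t)$. Lemma \ref{lmDict} gives the first claim.

The socle of $R^e/K$ has dimension $t_1$ and is isomorphic to
$\Tor^R_2(R^e/K,\K)=\Tor^R_1(K,\K)$. Since $K$ has rank $e$ and projective
dimension at most one, $\mu(K)=e+t_1$.
\end{proof}

Let $\rho(c)$ be the largest integer $\rho\geqslant0$ with
$\binom{\rho+1}2\leqslant c$. A nonempty set has nonnegative dimension, so the
case $e=1$ of the lemma contains a classical bound. For an ideal $J$ of colength
$c$ in two variables, with associated type $p$,
\begin{equation}\label{eqPlane}
\mu(J)-1=p_1\leqslant\rho(c).
\end{equation}

\section{Estimates for the equation $x^ey$}

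This section contains the computations needed for points of multiplicity three
and four. We treat the monomial $x^ey$ first and then degenerate to it. Only
Corollary \ref{coroBounds} is used afterwards.

Let $R'=\K[[x,z]]$. For any integer $k$, we write $\binom k2=k(k-1)/2$, which is
nonnegative.

\begin{lm}\label{lmHom}
Let $T$ be an $R'$-module of finite length, of type $t$ over $\K[[z]]$. The
pairs $(J,\psi)$, with $J\subset R'$ an ideal of colength $c$ and
$\psi\in\Hom_{R'}(J,T)$, form a variety of dimension at most
\[c+\gamma(t)-\min_{0\leqslant k\leqslant\rho(c)}\binom{t_1-k}2 .\]
\end{lm}
\begin{proof}
For $s\in\K$, let $T_s$ be $T$ with the action of $x$ multiplied by $s$. Let
$D_{r,s}$ be the set of $J$ with $\dim\Hom(J,T_s)\geqslant r$. The dimension to
be bounded is $\max_r(r+\dim D_{r,1})$. For fixed $r$, the $D_{r,s}$ are the
fibres of a projective family over $\A^1$. Those with $s\neq0$ are isomorphic to
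each other, by rescaling $x$. So $\dim D_{r,1}\leqslant\dim D_{r,0}$, and we may
assume that $xT=0$.

Let $P$ be the kernel of $x$ on $R'/J$, and let $p$ be its type. The map
$J/xJ\to\K[[z]]$ has kernel $P$ and nonzero image, so
$J/xJ\cong P\oplus\K[[z]]$. Hence $\dim\Hom(J,T)=|t|+\sum p_it_i$. By Lemma
\ref{lmType}, the pairs with a given $p$ form a set of dimension at most
\[c-\gamma(p)+|t|+\sum_i p_it_i=c+\gamma(t)-\sum_i\binom{t_i-p_i}2 .\]
We conclude with \eqref{eqPlane}.
\end{proof}

Fix $e\geqslant1$. To an ideal $I\in\HH^n(x^ey)$ we attach
\[K(I)=(I:y)/(x^e)\subset S/(x^e)=R^e,\qquad J(I)=(I+(y))/(y)\subset R' .\]
Multiplication by $y$ gives an exact sequence
\begin{equation}\label{eqKJ}
0\to K(I)\to I/(x^ey)\to J(I)\to0 .
\end{equation}
Let $c(I)$ be the colength of $J(I)$, so that $K(I)$ has colength $n-c(I)$. Let
$\sigma(I)$ be the dimension of the socle of $R^e/K(I)$ as an $R$-module.

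\begin{lm}\label{lmStrata}
Let $D$ be the dimension of the locus in $\HH^n(x^ey)$ where $c(I)=c$ and
$\sigma(I)=\sigma$, assumed nonempty. Put $\beta(n,c)=en-(e-1)c$. Then
\begin{align*}
D&\leqslant\beta(n,c),\\
D+\sigma&\leqslant\beta(n,c)+\rho(c)+1,\\
D+2\sigma&\leqslant\beta(n,c)+2\rho(c)+3 .
\end{align*}
\end{lm}
\begin{proof}
Fix $K=K(I)$ and $J=J(I)$. Put $M=R^e/K=S/(I:y)$, and let $T$ be the kernel of
$y$ on $M$. Since $S=R'\oplus yS$, each $g\in J$ determines a unique
$\varphi(g)\in M$ with $g+y\varphi(g)\in I$. The map $\varphi$ is $R'$-linear,
and it determines $I$. As $I\subset(I:y)$, we have $g+y\varphi(g)=0$ in $M$. So
two possible maps $\varphi$ differ by an element of $\Hom_{R'}(J,T)$.

Now fix the type $t$ of $T$, which has $t_1=\sigma$. By Lemma \ref{lmType}, $K$
varies in dimension at most $e(n-c)-\gamma(t)$. For each $K$, Lemma \ref{lmHom}
bounds the dimension of the set of pairs $(J,\varphi)$. The terms $\gamma(t)$
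cancel, and we get
\[D\leqslant\beta(n,c)-\binom{\sigma-k}2\qquad\text{for some }
0\leqslant k\leqslant\rho(c).\]
The three claims follow, since $u-\binom u2\leqslant1$ and
$2u-\binom u2\leqslant3$ for every integer $u$.
\end{proof}

\begin{prop}\label{propChains}
Let $c\geqslant1$, $\rho=\rho(c)$ and $\rho'=\rho(c-1)$. The chains in
$\FF^n(x^ey)$ with $c(I_n)=c$ form a set of dimension at most
\[en-(e-1)c+\max(2\rho+2,\ \rho+2\rho').\]
\end{prop}
\begin{proof}
An inclusion $I^-\subset I^+$ of colength one, between ideals containing $x^ey$,
changes exactly one of $K$ and $J$. Call it a $K$-step or a $J$-step
accordingly. We count the parameters of a single step.
\begin{enumerate}
\item[(a)] In a $K$-step, $I^+/I^-$ is a line in the socle of
$y(S/I^-)\cong R^e/K(I^-)$. Given $I^-$, there are at most $\sigma(I^-)-1$
parameters. Moreover $\sigma(I^+)\leqslant\sigma(I^-)+1$, because $K(I^+)$ needs
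at most one more generator over $R$ than $K(I^-)$.
\item[(b)] In a $J$-step, $I^-$ is the preimage of $J(I^-)$ in $I^+$. Given
$I^+$, there are at most $\rho(c(I^+))$ parameters, by \eqref{eqPlane}.
\item[(c)] By \eqref{eqKJ}, the module $I^+/(x^ey)$ has at most
$e+\sigma(I^+)+\rho(c(I^+))+1$ generators. Given $I^+$, a step of either kind
has at most $e+\sigma(I^+)+\rho(c(I^+))$ parameters.
\end{enumerate}

There are four cases, according to the kinds of $I_n\subset I_{n-1}$ and of
$I_{n-1}\subset I_{n-2}$, in this order. In each case we project the chain to
one of its members, whose socle invariant we call $\sigma$. We bound the fibre
by (a), (b) and (c), and the total dimension by Lemma \ref{lmStrata}. With
$\beta=\beta(n,c)$, the result is as follows.
\[
\begin{array}{c|c|c|c|c}
\text{steps}&\text{member}&\text{its pair }(n,c)&\text{fibre}&\text{total}\\
\hline
KK&I_n&(n,c)&(\sigma-1)+\sigma&\beta+2\rho+2\\
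JK&I_{n-1}&(n-1,c-1)&\rho'+(\sigma-1)&\beta+2\rho'-1\\
JJ&I_{n-2}&(n-2,c-2)&2\rho'&\beta+2\rho'-2\\
KJ&I_{n-2}&(n-2,c-1)&\rho'+(e+\sigma+\rho)&\beta+\rho+2\rho'
\end{array}
\]
The last line uses $\sigma(I_{n-1})=\sigma(I_{n-2})$ and
$\beta(n-2,c-1)=\beta-e-1$.
\end{proof}

A \emph{simple factor} of a form is an irreducible factor of multiplicity one. A
cubic has one unless it is a cube, and a quartic has one unless it is a square.

\begin{coro}\label{coroBounds}
Let $f\in S$.
\begin{enumerate}
\item[(i)] If $f$ is mild, then $\dim\HH^n(f)\leqslant2n-2$ for $n\geqslant1$.
\item[(ii)] If $f$ is mild, then $\dim\FF^n(f)\leqslant2n+3$.
\item[(iii)] Suppose that $f$ has order four and that its initial form is not a
square. Then the chains in $\FF^n(f)$ with $\ell(S/(I_n+\m^4))\geqslant19$ form
a set of dimension at most $3n-9$.
\end{enumerate}
\end{coro}
\begin{proof}
In (i) and (ii), we may multiply $f$ by general linear forms and assume that it
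has order three. So in all cases $f$ has order $e+1$, with $e=2$ or $3$, and its
initial form has a simple factor. The plane curve defined by this form then has
a smooth point. Choose linear coordinates in which this point is $[1:0:0]$, with
tangent line $y=0$. The initial form becomes $x^ey$ plus terms of degree at
least two in $y,z$. Hence
\[f_s=s^{-2e-3}f(s^2x,s^3y,s^3z)\]
is defined for all $s\in\K$, and $f_0=x^ey$. The loci in (i), (ii) and (iii),
taken for $f_s$, form projective families over $\A^1$ whose fibres for $s\neq0$
are isomorphic. By semicontinuity, we may assume $f=x^ey$.

(i) For $c(I)\geqslant2$, use Lemma \ref{lmStrata}. If $c(I)=1$, then $I$ has
the form $(y^n,x-g(y),z-g'(y))$ with $g(0)=g'(0)=0$. This leaves at most $2n-2$
parameters.

(ii) Use Proposition \ref{propChains}. We have $c\geqslant\binom{\rho+1}2$, and
both $2\rho+2$ and $3\rho$ are at most $\binom{\rho+1}2+3$.

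(iii) The image of $y$ on $S/(I_n+\m^4)$ is a quotient of $S/\m^3$, which has
length $10$. So $c=c(I_n)\geqslant9$ and $\rho\geqslant3$. Proposition
\ref{propChains} gives $3n-9$ for $c=9$ and $3n-10$ for $c=10$. For
$c\geqslant11$ it gives at most $3n-2c+3\rho\leqslant3n-10$.
\end{proof}

\section{A lower bound near a minimal non-smoothable scheme}

The upper bounds above will be played against a lower bound, which we now prove.
We identify the finite subschemes of $\A^3$ supported at the origin with ideals
of $S$.

\begin{prop}\label{propLower}
Let $n\geqslant2$, and let $U\subset(\A^3)^{[n]}$ be a nonempty open subset
stable under translations. Assume that every member of $U$ is supported at one
point, and that all its subschemes of length $n-1$ are smoothable. Then the
chains $I_n\subset I_{n-1}\subset I_{n-2}$ in $S$ with $I_n\in U$ form a variety
of dimension at least $3n-4$.
\end{prop}
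\begin{proof}
Let $B$ be the smoothable component of $(\A^3)^{[n-1]}$, and let $\mathcal I$ be
the universal ideal on $B\times\A^3$. This product is irreducible of dimension
$3n$. The scheme $\PP(\mathcal I)$ of one-dimensional quotients parametrizes the
pairs $Z_{n-1}\subset Z_n$ with $Z_{n-1}\in B$. The condition $Z_n\in U$ defines
a nonempty open subset $\tilde U\subset\PP(\mathcal I)$.

Choose a point of $\tilde U$ at which the dimension $\tau$ of the socle of
$\OO_{Z_{n-1}}$ is minimal. Let $\OO$ be the local ring of $\A^3$ at the
support. The ideal of $Z_{n-1}$ has rank one, so its minimal resolution has the
form
\[0\to\OO^{\tau}\to\OO^{\mu+\tau-1}\to\OO^{\mu}.\]
Since $\mathcal I$ is flat over $B$, the presentation extends to a neighbourhood
in $B\times\A^3$. Locally, $\PP(\mathcal I)$ is thus cut out by $\mu+\tau-1$
equations in $B\times\A^3\times\PP^{\mu-1}$. Therefore
$\dim\tilde U\geqslant3n-\tau$.

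Over every point of $\tilde U$, the subschemes $Z_{n-2}\subset Z_{n-1}$ form a
projective space of dimension at least $\tau-1$. So the chains
$Z_{n-2}\subset Z_{n-1}\subset Z_n$ with $Z_n\in U$ form a variety of dimension
at least $3n-1$. Fixing the support lowers this by three.
\end{proof}

\begin{coro}\label{coroLower}
Under the same hypotheses, there is an ideal $I\subset S$ in $U$ with the
following property. Let $d\geqslant1$, $f\in I\cap\m^d$ and
$h=\ell(S/(I+\m^d))$. Then the chains in $\FF^n(f)$ with
$\ell(S/(I_n+\m^d))=h$ form a set of dimension at least $2n-4+h$.
\end{coro}
\begin{proof}
Among the chains of Proposition \ref{propLower}, choose an irreducible locally
closed subvariety $F$ of dimension at least $3n-4$ on which the Hilbert function
of $S/I_n$ is constant. Let $I$ be the smallest ideal of one chain in $F$. The
spaces $(I_n+\m^d)/I_n$ form a vector bundle of rank $n-h$ on $F$. The class of
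$f$ is a section which vanishes at the chosen chain. Its zero locus has
dimension at least $(3n-4)-(n-h)$.
\end{proof}

\section{Irreducibility of $X^{[n]}$}

We first smooth in $\A^3$, and then return to the surface. A finite subscheme of
$\A^3$ is called \emph{mild} if, at each point of its support, its completed
ideal contains a mild element. Subschemes of a mild scheme are mild.

\begin{thm}\label{thmMild}
Every mild finite subscheme of $\A^3$ is smoothable.
\end{thm}
\begin{proof}
We check first that mildness is an open condition. Suppose that a polynomial in
the ideal of $Z$ has a $3$-jet at $p$ which is not the cube of a linear form. It
extends to a section of the universal ideal near $Z$. Cubes form a closed cone,
so the same property holds at all pairs near $(Z,p)$. Thus the pairs $(Z,p)$
where mildness fails form a closed subset of the universal family, which is
finite over the Hilbert scheme. Its image is closed, as required.

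Let $U$ be the set of mild non-smoothable subschemes of length $n$. It is open
and stable under translations. Suppose that it is nonempty, with $n$ minimal. By
minimality, $U$ satisfies the hypotheses of Proposition \ref{propLower}. Let
$I\in U$ be given by Corollary \ref{coroLower}. Schemes of embedding dimension
at most two are smoothable \cite{Fo}, so $I\subset\m^2$.

If $I$ contains an element $f$ of order two, take $d=2$ and $h=4$. We obtain
$\dim\FF^n(f)\geqslant2n$, contrary to Proposition \ref{propDouble}.

Otherwise $I\subset\m^3$. Take a mild $f\in I$, with $d=3$ and $h=10$. We obtain
$\dim\FF^n(f)\geqslant2n+6$, contrary to Corollary \ref{coroBounds}(ii).
\end{proof}

\begin{thm}\label{thmSurfaces}
Let $X$ be a surface whose completed local rings at closed points all have the
form $S/(f)$ with $f$ mild. Then $X^{[n]}$ is irreducible of dimension $2n$ for
every $n$.
\end{thm}
\begin{proof}
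Let $Z\in X^{[n]}$ be supported at one point, with completed local ring $S/(f)$.
View $Z$ as a subscheme of $\A^3$, and let $\Lambda$ be the completed local ring
of $(\A^3)^{[n]}$ at $Z$. By Theorem \ref{thmMild}, $\dim\Lambda\geqslant3n$.
The infinitesimal deformations of $Z$ in $X$ are its deformations in $\A^3$ on
which $f$ vanishes. The universal quotient is free of rank $n$ over $\Lambda$,
so this vanishing is given by $n$ equations. Hence $X^{[n]}$ has dimension at
least $2n$ at $Z$. By the local product structure, the same holds for any
support. Thus every irreducible component of $X^{[n]}$ has dimension at least
$2n$.

By Corollary \ref{coroBounds}(i), the connected subschemes of length $k$ in $X$
vary in dimension at most $(2k-2)+2$. Those supported in the singular locus vary
in dimension at most $(2k-2)+1$. So the subschemes of length $n$ which meet the
singular locus form a set of dimension at most $2n-1$, and this set contains no
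component. Its complement is the Hilbert scheme of the smooth locus of $X$,
which is irreducible of dimension $2n$ \cite{Fo}.
\end{proof}

\begin{coro}\label{coroClasses}
Let $X$ be a normal surface in characteristic zero.
\begin{enumerate}
\item[(i)] If $X$ has rational singularities, then all $X^{[n]}$ are irreducible
if and only if these singularities are du Val.
\item[(ii)] If $X$ is log canonical, then all $X^{[n]}$ are irreducible if and
only if $X$ has only hypersurface singularities.
\end{enumerate}
\end{coro}
\begin{proof}
By Theorem \ref{thmEdim}, irreducibility forces hypersurface singularities.
Conversely, if $f=0$ is log canonical, then so is the pair formed with the
ambient threefold, by inversion of adjunction \cite{EM}. In any coordinates, $f$
then has order at most $10$ for the weights $(4,3,3)$. An equation which is not
mild lies in $(x^3)+\m^4$ in suitable coordinates, so it has order at least
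$12$. Hence $f$ is mild and Theorem \ref{thmSurfaces} applies. This proves (ii).
It also proves (i), because the rational hypersurface singularities are the du
Val singularities, and these are log canonical.
\end{proof}

\begin{rem}\label{remOpen}
For normal surfaces in characteristic zero, the cases left undecided are the
hypersurface points to which Proposition \ref{propWeights} does not apply and
which have either multiplicity four, or a triple plane as tangent cone. The cone
over a smooth plane quartic is an example. The weighted blow-up with weights
$(a,b,1)$ has discrepancy $a+b$, and by \cite{Ka} these blow-ups are the
divisorial contractions to a smooth point of a threefold. It is therefore
natural to ask whether irreducibility for all $n$ is equivalent to the pair
$(\A^3,\frac12X)$ being canonical. We do not prove this.
\end{rem}

\section{Further study of $(\A^3)^{[n]}$}

In this last section, $\operatorname{char}\K\neq3$. A vector space consisting of
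cubes of linear forms then has dimension at most one. So an ideal $I\subset S$
with no mild element satisfies
\begin{equation}\label{eq19}
I\subset\m^3\qquad\text{and}\qquad\ell(S/(I+\m^4))\geqslant19 .
\end{equation}
For a finite local algebra with maximal ideal $\mathfrak n$, we write
$H(i)=\dim\mathfrak n^i/\mathfrak n^{i+1}$.

\begin{thm}\label{thmAlgebras}
A finite local algebra with $H(1)\leqslant3$ and $H(3)\leqslant8$ is smoothable.
There exist non-smoothable ones with $H(1)=3$ and $H(3)=9$.
\end{thm}
\begin{proof}
The first claim follows from \eqref{eq19} and Theorem \ref{thmMild}.

For the second, use the weights $(3,1,1)$ and take $d=9$ and $n=n_r$ large in
Lemma \ref{lmWeights}. Let $E\subset S/\m^n$ be the affine space of equations of
weighted order at least $9$ in which $x^3$ has coefficient $1$. Its codimension
$\kappa$ does not depend on $n$. The pairs $(f,I)$ with $f\in E$ and
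$I\in\HH^n(f)$ form a variety of dimension at least $\dim E+(9/4-o(1))n$. For
fixed $I$, the equation $f$ varies in dimension at most $\dim E+\kappa-n$. So
the ideals $I$ that occur form a family of dimension at least
$(13/4-o(1))n>3n$, and one of them is not smoothable. It contains an element of
order three, so $H(3)\leqslant9$. Equality holds by the first claim.
\end{proof}

\begin{thm}\label{thm23}
The scheme $(\A^3)^{[n]}$ is irreducible for $n\leqslant23$.
\end{thm}
\begin{proof}
Let $n$ be the least length of a non-smoothable subscheme of $\A^3$, and suppose
that $n\leqslant23$. The set $U$ of non-smoothable subschemes of length $n$
satisfies the hypotheses of Proposition \ref{propLower}. Let $I\in U$ be given
by Corollary \ref{coroLower}. By Theorem \ref{thmMild} and \eqref{eq19}, the
number $h=\ell(S/(I+\m^4))$ is at least $19$.

The image of $I\cap\m^4$ in $\m^4/\m^5$ has codimension at most
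$n-h\leqslant4$, hence dimension at least $11$. The squares of quadratic forms
make up a cone of dimension $6$. So $I$ contains an element $f$ of order four
whose initial form is not a square. Corollary \ref{coroLower} with $d=4$ and
Corollary \ref{coroBounds}(iii) give
\[2n+15\leqslant2n-4+h\leqslant3n-9 .\]
Thus $n\geqslant24$, a contradiction.
\end{proof}

\begin{thebibliography}{CGGS}

\bibitem[AIK]{AIK} A. Altman, A. Iarrobino, S. Kleiman, Irreducibility of the
compactified Jacobian, in \emph{Real and complex singularities (Oslo, 1976)},
Sijthoff and Noordhoff, 1977, 1--12.

\bibitem[Ba]{Ba} V. Baranovsky, The variety of pairs of commuting nilpotent
matrices is irreducible, \emph{Transform. Groups} 6 (2001), 3--8.

\bibitem[BE]{BE} M. Bulois, L. Evain, Nested punctual Hilbert schemes and
commuting varieties of parabolic subalgebras, \emph{J. Lie Theory} 26 (2016),
497--533.

\bibitem[BJ]{BJ} J. Buczy\'nski, J. Jelisiejew, Finite schemes and secant
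varieties over arbitrary characteristic, \emph{Differential Geom. Appl.} 55
(2017), 13--67.

\bibitem[CEVV]{CEVV} D. Cartwright, D. Erman, M. Velasco, B. Viray, Hilbert
schemes of 8 points, \emph{Algebra Number Theory} 3 (2009), 763--795.

\bibitem[CGGS]{CGGS} A. Craw, S. Gammelgaard, \'A. Gyenge, B. Szendr\H{o}i,
Punctual Hilbert schemes for Kleinian singularities as quiver varieties,
\emph{Algebr. Geom.} 8 (2021), 680--704.

\bibitem[Ch]{Ch} J.-J. Chen, On threefold canonical thresholds,
\emph{Adv. Math.} 404 (2022).

\bibitem[CY]{CY} A. Craw, R. Yamagishi, Hilbert schemes of points on canonical
surfaces, arXiv:2607.08913.

\bibitem[DJNT]{DJNT} T. Douvropoulos, J. Jelisiejew, B. I. U. N{\o}dland,
Z. Teitler, The Hilbert scheme of 11 points in $\mathbb C^3$ is irreducible, in
\emph{Combinatorial algebraic geometry}, Fields Inst. Commun. 80, 2017,
321--352.

\bibitem[EL]{EL} G. Ellingsrud, M. Lehn, Irreducibility of the punctual quotient
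scheme of a surface, \emph{Ark. Mat.} 37 (1999), 245--254.

\bibitem[EM]{EM} L. Ein, M. Musta\c{t}\u{a}, Inversion of adjunction for local
complete intersection varieties, \emph{Amer. J. Math.} 126 (2004), 1355--1365.

\bibitem[Fo]{Fo} J. Fogarty, Algebraic families on an algebraic surface,
\emph{Amer. J. Math.} 90 (1968), 511--521.

\bibitem[GL]{GL} M. Graffeo, P. Lella, Components of the nested Hilbert scheme
of few points, arXiv:2601.16765.

\bibitem[Ia1]{Ia1} A. Iarrobino, Reducibility of the families of 0-dimensional
schemes on a variety, \emph{Invent. Math.} 15 (1972), 72--77.

\bibitem[Ia2]{Ia2} A. Iarrobino, Compressed algebras: Artin algebras having
given socle degrees and maximal length, \emph{Trans. Amer. Math. Soc.} 285
(1984), 337--378.

\bibitem[Je]{Je} J. Jelisiejew, Open problems in deformations of Artinian
algebras, Hilbert schemes and around, arXiv:2307.08777, version of 2026.

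\bibitem[Ka]{Ka} M. Kawakita, Divisorial contractions in dimension three which
contract divisors to smooth points, \emph{Invent. Math.} 145 (2001), 105--119.

\bibitem[KK]{KK} S. Kleiman, H. Kleppe, Reducibility of the compactified
Jacobian, \emph{Compositio Math.} 43 (1981), 277--280.

\bibitem[MP]{MP} R. M. Mir\'o-Roig, J. Pons-Llopis, Reducibility of punctual
Hilbert schemes of cone varieties, \emph{Comm. Algebra} 41 (2013).

\bibitem[Re]{Re} C. J. Rego, The compactified Jacobian, \emph{Ann. Sci. \'Ecole
Norm. Sup.} 13 (1980), 211--223.

\bibitem[Sp]{Sp} N. Spaltenstein, The fixed point set of a unipotent
transformation on the flag manifold, \emph{Indag. Math.} 38 (1976), 452--456.

\bibitem[Zh]{Zh} X. Zheng, Irreducibility of the Hilbert schemes of points on
surfaces with Kleinian singularities, \emph{Comm. Algebra} 51 (2023).

\end{thebibliography}
\end{document}
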